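# Flory exponents for heavy-tailed last passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar last passage percolation with weight tails of order $x^{-\alpha}$, $2<\alpha<5$, is predicted to have fluctuation exponent $3/(2\alpha-1)$ and wandering exponent $(\alpha+1)/(2\alpha-1)$. We prove this for the Poisson model when $2<\alpha<7/2$, with bounds sharp up to constants, and we prove the analogue in every dimension. For the i.i.d. model on $\mathbb Z^2$ with $2<\alpha<3$, we prove that the curvature measure of the limit shape is doubling. We deduce that the predicted exponents hold in a dense set of directions, and that the Flory relation between the two fluctuation scales holds in every direction.

## 1. Introduction

### 1.1 The models

Let $q=d+1\ge2$ and $\alpha>q$. Let $X\ge0$ satisfy
$$c_0s^{-\alpha}\le \mathbb P(X>s)\le C_0s^{-\alpha}\qquad(s\ge1).$$
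In the *lattice model*, $\mathbb G=\mathbb Z^q$ and every point is a site. In the *Poisson model*, $\mathbb G=\mathbb R^q$ and the sites form a rate-one Poisson process. The sites carry independent copies of $X$.

For $x\le y$ in the coordinatewise order, let $L(x,y)$ be the largest total weight of a chain of sites in $[x,y]\setminus\{x\}$. A maximizing chain is a *geodesic*. Put $L(x)=L(0,x)$, and call $t(x)=x_1+\dots+x_q$ the *time* of $x$. The shape function $g(x)=\lim_k \mathbb E L(\lfloor kx\rfloor)/k$ is finite.

A *direction* is a vector $v$ with positive coordinates and $t(v)=1$. Put $x_n=nv$ in the Poisson model, and $x_n=(\lfloor nv_1\rfloor,n-\lfloor nv_1\rfloor)$ on $\mathbb Z^2$. Let $\mathrm{TF}_n$ be the largest distance from the line $\mathbb Rv$ to a site on a geodesic from $0$ to $x_n$.

We say that $v$ **has scales $(a_n,b_n)$** if there are $c,C>0$ such that, for all large $n$ and all $K\ge1$,
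$$ca_n\le \mathbb E|L(x_n)-\mathbb EL(x_n)|\le Ca_n,\qquad |\mathbb EL(x_n)-ng(v)|\le Ca_n,$$
$$\mathbb P(\mathrm{TF}_n\ge cb_n)\ge c,\qquad \mathbb P(\mathrm{TF}_n>Kb_n)\le C/K.$$

The Flory argument equates $a_n$ with two quantities: the largest weight $(nb_n^d)^{1/\alpha}$ in the region explored by the geodesic, and the cost $b_n^2/n$ of reaching it. This predicts $a_n=n^\chi$ and $b_n=n^\xi$, where
$$\chi=\frac{q+1}{2\alpha-q+1},\qquad \xi=\frac{\alpha+1}{2\alpha-q+1}.$$
In the plane the prediction covers $2<\alpha<5$. It goes back to Zhang [16] and Krug [13]; see also [7, 10].

### 1.2 Previous results

Hambly and Martin [11] treated $\alpha<2$, where growth is superlinear. At $\alpha=q$, Ganguly, Ginsburg and Nam [9] proved a lower bound on the growth. Baslingker, Spivak and Virág [4] showed that its exact order is $n(\log n)^{(q+1)/(2q)}$, and determined $g(1,\dots,1)$ up to constants for every weight law.

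For $2<\alpha<5$, the authors of [9] write that a rigorous analysis of any last passage model "remains wide open". The results on heavy-tailed polymers in [3, 6, 8] concern temperatures that diverge with $n$. For rotationally invariant first passage percolation, [5, 2] prove the upper bound $\chi<1/2$.

Regarding the lattice shape, Janjigian, Rassoul-Agha and Seppäläinen [12] recently proved that $g$ is differentiable when the weights have more than four moments. They adapt an OpenAI manuscript on first passage percolation, and they announce a companion paper on strict concavity. Their theorem is qualitative and does not cover the tails considered here.

### 1.3 Results

**Theorem A.** *In the Poisson model, let $q\ge2$ and $q<\alpha<(3q+1)/2$. Then every direction has scales $(n^\chi,n^\xi)$.*

On $\mathbb Z^2$, identify $u\in[0,1]$ with $(u,1-u)$. Let $\nu=-g''$ be the curvature measure on $(0,1)$. Call $v$ *curved* if some affine function $\ell$ satisfies $\ell(u)-g(u)\asymp(u-v)^2$ near $v$.

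**Theorem B.** *On $\mathbb Z^2$, let $2<\alpha<3$. Then $g$ is $C^1$ and strictly concave on $(0,1)$. For each compact interval in $(0,1)$ there are $c,C,\delta>0$ such that all its subintervals $I\subset I'$ satisfy*
$$c\Big(\frac{|I|}{|I'|}\Big)^{1/\delta}\le\frac{\nu(I)}{\nu(I')}\le C\Big(\frac{|I|}{|I'|}\Big)^{\delta}.\tag{1}$$
*In particular, $g'$ and its inverse are locally Hölder continuous. The curved directions are dense.*

Put $\Omega_v(\theta)=2g(v)-g(v+\theta)-g(v-\theta)$.

**Theorem C.** *Consider the model on $\mathbb Z^2$.*

1. *If $2<\alpha<7/2$, every curved direction has scales $(n^{3/(2\alpha-1)},n^{(\alpha+1)/(2\alpha-1)})$. For $2<\alpha<3$, this therefore holds in a dense set of directions.*
2. *If $2<\alpha<3$, every direction $v$ has scales $(a_n,b_n)$, defined for large $n$ by*
$$a_n=(nb_n)^{1/\alpha}=n\,\Omega_v(b_n/n).$$
*Moreover, $b_n\le Cn^{1-\delta'}$ for some $\delta'>0$. For Lebesgue-almost every $v$ we have $b_n\ge cn^\xi$, and for $\nu$-almost every $v$ we have $b_n\le Cn^\xi$.*

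The range in Theorem A is exactly $1/2<\chi<1$. We do not reach $7/2\le\alpha<5$ in the plane. We also do not prove that a prescribed lattice direction, such as the diagonal, is curved.

### 1.4 Method

The main difficulty is that small weights produce the linear growth, so they cannot be discarded. We show instead that taking an exponential moment costs only a convex distortion of the weights (Lemma 1). Together with a first-moment insertion bound, modelled on the one in [4], this gives a recursion for the shape functions of distorted weights. The recursion closes when $\chi>1/2$ (Section 3).

A block argument in the spirit of Alexander [1] transfers the bounds to finite distances (Section 4). Section 5 derives the fluctuation scales. Section 6 compares upper and lower bounds on the effect of the large weights to obtain regularity of $g$.

## 2. Two inequalities

A *weight map* is a nondecreasing $\psi:[0,\infty)\to[0,\infty)$ with $\psi(s)\le Cs$. A subscript $\psi$ means that each weight $X$ is replaced by $\psi(X)$. A numerical subscript $w$ refers to the map $s\mapsto s\wedge w$. Let
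$$\mathbb G_+=\mathbb G\cap[0,\infty)^q,\qquad \Sigma=\{u\in[0,\infty)^q:t(u)=1\}.$$

We use the following known facts. The function $g_\psi$ is finite, concave, homogeneous of degree one, and continuous on $[0,\infty)^q$. Also $\mathbb EL_\psi(x)\le g_\psi(x)$ on $\mathbb G_+$. On the lattice, Martin [14] proves these facts whenever $\int_0^\infty\mathbb P(X>s)^{1/q}ds<\infty$.

In the Poisson model, volume-preserving diagonal maps show that the law of $L_\psi(x)$ depends only on $x_1\cdots x_q$. Hence
$$g_\psi(x)=g_\psi(1,\dots,1)(x_1\cdots x_q)^{1/q},$$
and the constant is finite for $\alpha>q$ by [4, Theorem 4].

In both models, $L(x,y)$ depends only on sites with times in $(t(x),t(y)]$.

A *frame* consists of a point $v\in\Sigma$ and a linear form $\ell$ on $\mathbb R^q$. Let $z(x)\in\mathbb R^d$ be the first $d$ coordinates of $x-t(x)v$, and let $|\cdot|$ be the maximum norm. Put
$$\bar L_\psi(x,y)=L_\psi(x,y)-\ell(y-x),\qquad \bar g_\psi=g_\psi-\ell.$$
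For $\rho\ge0$, define
$$S_\psi(\rho)=\max_{u\in\Sigma}\{\bar g_\psi(u)+\rho|z(u)|\}=\sup_{x\in\mathbb G_+\setminus\{0\}}\frac{\mathbb E\bar L_\psi(x)+\rho|z(x)|}{t(x)}.$$
This quantity is nondecreasing in $\rho$, and nondecreasing and convex in $\psi$. By monotone convergence, $S_w(\rho)\uparrow S(\rho)$ as $w\to\infty$.

Finally, put $\phi_\lambda(s)=s/(1-\lambda s)$ for $\lambda s<1$. This is convex in $\lambda$, and $\phi_\lambda\circ\phi_{\lambda'}=\phi_{\lambda+\lambda'}$.

**Lemma 1.** *Let $Z_\psi$ be the supremum of $\bar L_\psi(x,y)$ over a bounded nonempty set of pairs $x\le y$. If $\psi\le1/(2\lambda)$, then*
$$\log\mathbb Ee^{\lambda Z_\psi}\le\lambda\,\mathbb EZ_{\phi_\lambda\circ\psi}.$$

*Proof.* We tensorize a one-variable inequality, in the manner of Maurey [15]. Rescale so that $\lambda=1$, and write $\hat y=e^y-1\le\phi_1(y)$.

Suppose $f(u,y)$ is nondecreasing, convex and 1-Lipschitz in $y\ge0$, and that $f(u,0)=f_0$ does not depend on $u$. Write $f(u,y)-f_0=\sigma y$ with $\sigma=\sigma(u,y)\in[0,1]$. Convexity gives
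$$e^{\sigma y}-1\le\sigma\hat y\le f(u,\hat y)-f_0.$$
Taking expectations and using $1+s\le e^s$, we get, for any random pair $(U,Y)$,
$$\mathbb Ee^{f(U,Y)}\le\exp\mathbb Ef(U,\hat Y).$$

As a function of the position and weight of one site, $Z$ has the properties assumed of $f$. These properties survive averaging over the other sites. Applying the inequality to one site at a time proves the lemma for finitely many independent position–weight pairs. This covers the lattice.

In the Poisson model, $Z$ depends on a bounded region $B$. Take $k$ independent uniform points in $B$, and set each weight to zero with probability $1-|B|/k$. Let $k\to\infty$. Conditioning on the number of retained points and using dominated convergence shows that both sides converge. ∎

**Lemma 2.** *Let $\psi\le1/(2\lambda)$ and $w,\delta>0$. Put $\psi'(s)=\phi_\lambda(\psi(s\wedge w))$. Then*
$$S_\psi(\rho)\le S_{\psi'}(\rho+\delta)+\frac{C\,\mathbb P(X>w)}\lambda\Big(1+\frac1{\lambda\delta}\Big)^d.$$

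*Proof.* Put $a=\mathbb P(X>w)$. The $\psi$-environment is stochastically dominated by the sum of two independent environments:

- a background with weights $\psi(X\wedge w)$;
- a Bernoulli or Poisson set of density $a$, each point of which carries a bonus $1/\lambda$.

On the lattice, this follows by comparing tail probabilities below and above $\psi(w)$. In the Poisson model, it follows by splitting the sites according to whether $X>w$.

Let $L'$ denote background passage times, and put $S'=S_{\psi'}(\rho+\delta)$. Lemma 1 gives
$$\mathbb Ee^{\lambda\bar L'(y)}\le\exp\big(\lambda S't(y)-\lambda(\rho+\delta)|z(y)|\big).$$

We sum over the bonus points $y_1<\dots<y_k$ used by a chain from $y_0=0$ to $y_{k+1}=x$. The background passage times between consecutive points are independent. Also $\sum_i|z(y_{i+1}-y_i)|\ge|z(x)|$.

At a fixed time, the sum or integral of $e^{-\lambda\delta|z|}$ over space is at most $V=C(1+1/(\lambda\delta))^d$. The choices of times contribute at most $t(x)^k/k!$. Therefore
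$$\mathbb Ee^{\lambda\bar L_\psi(x)}\le e^{\lambda S't(x)-\lambda\rho|z(x)|}\sum_{k\ge0}\frac{(eaVt(x))^k}{k!}.$$
Jensen's inequality completes the proof. ∎

## 3. The recursion over weight scales

Fix $A\ge1$ and $\gamma\ge0$ such that
$$\beta:=\alpha-q-d\gamma\in(0,1).$$
Given $0<\rho_1\le1$, define for dyadic $w\in\{1,2,4,\dots\}$
$$\rho_w=\rho_1w^{-\gamma},\qquad h_w=w^{q-\alpha}\rho_w^{-d}=\rho_1^{-d}w^{-\beta},\qquad \Psi_w(s)=\phi_{1/(4w)}(s\wedge w).$$
For dyadic $M$, consider the condition
$$S_w(\rho_w)\le Ah_w\quad\text{for all dyadic }w\le M.\tag{$U_M$}$$

In Propositions 3, 4 and 6, constants depend only on $q,\gamma,A$ and the law of $X$. They do not depend on the frame, on $\rho_1$, or on $M$.

**Proposition 3.** *Under $(U_M)$:*

(a) $S_{\Psi_M}(\rho_M/2)\le Ch_M$;

(b) $S(\rho_M/4)\le Ch_M$;

(c) $\bar g_M(u)\ge2\bar g(u)-Ch_M$ *for every direction $u$.*

*Proof.* Fix $\varepsilon>0$ with $\varepsilon d<\min(1-\beta,\alpha-q)$.

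(a) For dyadic $w\le M$, put
$$r_w=\rho_w\big(1-\tfrac12(w/M)^\varepsilon\big),\qquad H_w=h_w(M/w)^{\varepsilon d},\qquad\sigma_w=S_{\Psi_w}(r_w).$$
Then $r_{w/2}-r_w\ge c\rho_w(w/M)^\varepsilon$. We prove that $\sigma_w\le CH_w$, which is (a) when $w=M$.

Let $J\ge16$ be an integer, chosen below. Suppose first that $w<2^J$. Since $\Psi_w(s)\le s\wedge w+s/3$ and $H_w\ge2^{-J}$, we have $\sigma_w\le C_JH_w$.

Now let $w\ge2^J$. Apply Lemma 2 to $\Psi_w$, with $\lambda=1/(4w)$, cutoff $2^{-J}w$, and $\delta=r_{w/2}-r_w$. It gives
$$\sigma_w\le S_{\psi'}(r_{w/2})+C_JH_w,\tag{2}$$
where, with $y=s\wedge2^{-J}w$,
$$\psi'(s)=\phi_{1/(2w)}(y)\le y+y^2/w.$$

We dominate $\psi'$ by a convex combination of maps from lower scales. Consider $m(\Psi_m(y)-y)$ for dyadic $m<w$. If $m\ge y$, it is at least $y^2/4$, and there are at least $J$ such $m$. If $m<y$, it is at least $-my$, and these $m$ sum to less than $2y$. Hence
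$$\sum_{m<w}m(\Psi_m(y)-y)\ge(J/4-2)y^2\ge Jy^2/8.$$

Put $\tau_m=8m/(Jw)$, so that $\tau:=\sum_{m<w}\tau_m\le1/2$. The last inequality and monotonicity give
$$\psi'(s)\le(1-\tau)\big(s\wedge\tfrac w2\big)+\sum_{m<w}\tau_m\Psi_m(s).$$
By convexity of $S$, condition $(U_M)$, and (2),
$$\sigma_w\le C_JH_w+\frac8J\sum_{m<w}\frac mw\,\sigma_m.$$

Since $H_m=H_w(w/m)^{\beta+\varepsilon d}$ and $\beta+\varepsilon d<1$, we have $\sum_{m<w}(m/w)H_m\le C_*H_w$, with $C_*$ independent of $J$. Choose $J\ge16C_*$. Induction gives $\sigma_w\le2C_JH_w$.

(b) For dyadic $w>M$, choose $\delta_w=c\rho_M(M/w)^\varepsilon$ with $\sum_{w>M}\delta_w=\rho_M/4$. Apply Lemma 2 to $\Psi_w$, with $\lambda=1/(4w)$ and cutoff $w/2$. The resulting map is exactly $\Psi_{w/2}$. Thus, for all $r\ge0$,
$$S_{\Psi_w}(r)\le S_{\Psi_{w/2}}(r+\delta_w)+Ch_M(M/w)^{\alpha-q-\varepsilon d}.$$
Summing and using (a) gives $S_w(\rho_M/4)\le S_{\Psi_w}(\rho_M/4)\le Ch_M$. Let $w\to\infty$.

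(c) Let $\ell_0\ge g_M$ be a linear form that equals $g_M$ at $u$. Put $\ell'=(\ell+\ell_0)/2$. For $w\le M$,
$$g_w-\ell'\le\tfrac12(g_w-\ell).$$
So the frame $(v,\ell')$ satisfies $(U_M)$ with $\rho_1/2$ in place of $\rho_1$. Part (b) gives $g(u)\le\ell'(u)+Ch_M$, which rearranges to (c). ∎

## 4. Finite distances

In Sections 4 and 5 we consider two cases:

- the lattice $\mathbb Z^2$, with any frame;
- the Poisson model, with $v=(1/q,\dots,1/q)$ and $\ell=g(v)t$.

Let $\theta>0$ be such that the *window* $\{u:t(u)=1,\ |z(u)|\le3\theta\}$ consists of directions. In particular $\theta<1$. Call $x\in\mathbb G_+$ *admissible* if $|z(x)|\le\theta t(x)$.

**Proposition 4.** *Assume $(U_M)$, and put $\rho=\rho_M$ and $h=\rho\theta$. Suppose that*
$$h\le Ah_M,\qquad S_M(\rho)\le Ah,\qquad \bar g_M\ge-Ah\ \text{ on the window}.$$
*Then, for every $T\ge8M$ and every admissible $x$ with $t(x)\le n$,*
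$$\mathbb E|\bar L_M(x)|\le Cn\Big(h+\frac{Mh_M}T\Big)+CT\log\Big(2+\frac{Th_M}{Mh}\Big).$$

*Proof.* For dyadic $w\le M$, define
$$\Delta_w(n)=\sup\{-\mathbb E\bar L_w(x):x\text{ admissible},\ t(x)\le n\}.$$
This is nonnegative and nonincreasing in $w$. On the window we have $\bar g_w\ge-G_w$, where $G_M=Ah$ and $G_w=Ch_w$ for $w<M$. The latter bound is Proposition 3(c) at level $w$.

**Step 1: upper deviations.** Fix $w\le M$ and $T\ge8w$. Put
$$\psi_i(s)=\phi_{i/T}(s\wedge w)\quad(i=1,2),\qquad f(x)=\mathbb E\bar L_w(x).$$
By convexity in $\lambda$,
$$\psi_1(s)\le\tfrac12(s\wedge w)+\tfrac12\psi_2(s),\qquad \psi_2(s)\le\big(1-\tfrac{8w}T\big)(s\wedge w)+\tfrac{8w}T\Psi_w(s).$$
Proposition 3(a) therefore gives
$$S_{\psi_2}(\rho/2)\le S_*:=Ah+Cwh_w/T.$$
Consequently, for $x\in\mathbb G_+$ with $t(x)\le n$,
$$\mathbb E\bar L_{\psi_1}(x)\le\tfrac12f(x)+\tfrac12nS_*-\tfrac14\rho|z(x)|.\tag{3}$$
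Lemma 1 also gives $\mathbb Ee^{\bar L_w(x)/T}\le e^{nS_*/T}$. By Jensen's inequality,
$$\mathbb E\,\bar L_w(x)^+\le T+nS_*.\tag{4}$$

**Step 2: a block inequality.** We claim that, for all $n,r>0$,
$$\Delta_w(n)\le4\Delta_w(r)+Cn\Big(h+G_w+\frac{wh_w}T\Big)+CT\log\Big(2+\frac T{hr}\Big).\tag{5}$$
It suffices to bound $-f(x)$ for admissible $x$ with $r<t(x)\le n$.

In the Poisson model we may take $x$ on the diagonal. Indeed, let $x'$ be the diagonal point with the same coordinate product as $x$. Then $t(x')\le t(x)$ and $\ell(x')=g(x)\ge\ell(x)-Ahn$. So $f(x)\ge f(x')-Ahn$.

In both models we now have
$$\frac1k\sum_{i=1}^kf(x^{i})\le f(x)\tag{6}$$
whenever $x^1,\dots,x^k\in\mathbb G_+$ all have time $t(x)$ and have average $x$.

In the Poisson model, (6) follows from the arithmetic–geometric mean inequality. On $\mathbb Z^2$, it holds because $f$ is concave on each antidiagonal. To see this, put $\mathbf e=(1,-1)$. Any two paths $0\to x+\mathbf e$ and $\mathbf e\to x$ meet, and exchanging their tails gives $f(x+\mathbf e)+f(x-\mathbf e)\le2f(x)$.

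Next choose a width $s\ge c\theta r$ and a vector $y\in\mathbb G_+$ with $t(y)\le r/4$, such that $y\pm a$ is admissible for every $a$ in
$$Q=\{a\in\mathbb G:t(a)=0,\ z(a)\in[0,s)^d\}.$$
The following choices work.

- In the Poisson model, take $y=rv/4$ and $s=\theta r/4$.
- On the lattice, put $r'=\lfloor r/4\rfloor$. If $\theta r'\ge1$, take $s=\lfloor\theta r'\rfloor$ and any $y$ with $t(y)=r'$ and $|z(y)|\le1$. Otherwise take $s=1$ and $y=0$.

Put $x^0=x-2y$. Then $t(x^0)\ge t(x)/2$, and the direction of $x^0$ lies in the window. Let
$$\Gamma=\{a\in\mathbb G:t(a)=0,\ z(a)\in s\mathbb Z^d\}.$$
For $j\in x^0+\Gamma$, set
$$Z^j_\psi=\sup\{\bar L_\psi(a,b):a\in Q,\ b\in j+Q,\ a\le b\}.$$
Discard those $j$ for which no such pair exists.

Extend a nearly optimal pair $(a,b)$ backwards to $-y$ and forwards to $j+y$. The two added increments are admissible, and they use sites independent of those that determine $(a,b)$. Hence
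$$\mathbb EZ^j_{\psi_1}\le\mathbb E\bar L_{\psi_1}(j+2y)+2\Delta_w(r).$$
By Lemma 1 and (3),
$$T\log\mathbb Ee^{Z_w^j/T}\le\tfrac12f(j+2y)+\tfrac12nS_*+2\Delta_w(r)-\tfrac14\rho|z(j+2y)|.\tag{7}$$

Cut a path from $0$ to $kx^0$ at the times $i\,t(x^0)$. Record which translate of $Q$ by $ix^0+\Gamma$ contains each cut point. This bounds $\bar L_w(kx^0)$ by a maximum over sequences $j_1,\dots,j_k\in x^0+\Gamma$ with sum $kx^0$. For each fixed sequence, the corresponding term is a sum of independent translates of $Z_w^{j_1},\dots,Z_w^{j_k}$.

The points $j_i+2y$ have average $x$, so (6) applies to them. Also,
$$\sum_je^{-\rho|z(j+2y)|/(4T)}\le C\Big(2+\frac T{hr}\Big)^d.$$
Bound the maximum of the exponentials by their sum, and use (7) and Jensen's inequality. Dividing by $k$ and letting $k\to\infty$ gives
$$-nG_w\le\bar g_w(x^0)\le\tfrac12f(x)+\tfrac12nS_*+2\Delta_w(r)+CT\log\Big(2+\frac T{hr}\Big).$$
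This proves (5).

**Step 3: iteration.** Put $n_w=w/h_w$. For $w\ge8$, apply (5) with $n=n_w$, $r=n_{w/8}$ and $T=8w$:
$$\Delta_w(n_w)\le4\Delta_{w/8}(n_{w/8})+Cw\log(2+h_w/h).$$
For $w<8$ we have $\Delta_w(n_w)\le C$. This is because $n_w\le C$, $hn_w\le Aw$, and $\ell(x)\le g(x)+Aht(x)$ for admissible $x$. Therefore
$$\Delta_M(n_M)\le CM\sum_{i\ge0}2^{-i}\log(2+8^ih_M/h)\le CM\log(2+h_M/h).$$

Apply (5) once more, with $w=M$, $r=n_M$ and the given $T$. Since $\mathbb E|Y|=2\mathbb EY^+-\mathbb EY$, combining the result with (4) proves the proposition. ∎

## 5. Fluctuations and wandering

Suppose that $\theta n\ge16$, and fix $x\in\mathbb G$ with $t(x)=n$ and $|z(x)|\le1$. Define
$$B=\{y\in\mathbb G:n/3\le t(y)\le2n/3,\ \theta n/8\le|z(y)|\le\theta n/4\}.$$
Its volume or cardinality satisfies $|B|\ge cn(\theta n)^d$. For $y\in B$, both $y$ and $x-y$ are admissible.

**Lemma 5.** *Suppose $\mathbb E|\bar L_M(y)|\le D$ for all admissible $y$ with $t(y)\le n$, and let $W\ge16(D+M)$. Let $\mathcal A$ be an event determined by the sites outside $B$, with $\mathbb P(\mathcal A)\ge3/4$. Then*
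$$\mathbb P\big(\mathcal A,\ \bar L(x)\ge W/2\big)\ge c\min\{1,n(\theta n)^dW^{-\alpha}\}.$$

*Proof.* Let $N$ count the sites $y\in B$ for which three conditions hold:

- the weight at $y$ exceeds $W$;
- the event $\mathcal A$ occurs;
- with the weight at $y$ set to zero, $\bar L_M(0,y)+\bar L_M(y,x)\ge-W/2$.

For fixed $y$, the last condition fails with probability at most $2(2D+M)/W\le1/4$. Put $\sigma=|B|\,\mathbb P(X>W)$. By independence, or by the Mecke formula, $\mathbb EN\ge\sigma/2$. Ignoring the last two conditions gives $\mathbb EN^2\le\sigma+\sigma^2$. Thus
$$\mathbb P(N>0)\ge\frac{\sigma}{4+4\sigma}.$$
If $N>0$, then $\mathcal A$ occurs and $\bar L(x)\ge W/2$. ∎

**Proposition 6.** *Assume that $g\le\ell$ and that $(U_M)$ holds. Assume also that $\bar g\ge-Ah_M$ on the window, and that $\rho_M\theta/h_M$ and $nh_M/M$ both lie in $[1/A,A]$. Let $\mathrm{TF}$ be the largest value of $|z(y)|$ over sites $y$ on geodesics from $0$ to $x$. Then, for $K\ge1$,*
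$$\mathbb E|\bar L(x)|\le CM,\qquad\mathbb E|L(x)-\mathbb EL(x)|\ge cM,$$
$$\mathbb P(\mathrm{TF}\ge\theta n/8)\ge c,\qquad\mathbb P(\mathrm{TF}>K\theta n)\le C/K.$$

*Proof.* **Upper bound on fluctuations.** By Proposition 3(c), the hypotheses of Proposition 4 hold with a larger constant in place of $A$. Taking $T=8M$ shows that Lemma 5 applies with $D=CM$. Since $L\ge L_M$ and $\mathbb E\bar L(x)\le0$,
$$\mathbb E|\bar L(x)|\le\mathbb E|\bar L_M(x)|+\mathbb E[\bar L(x)-\bar L_M(x)]\le2D.$$

**Lower bounds.** Take $W=32(D+M)$. Let $\mathcal A$ be the event that $\bar L(x)<W/4$ after all weights in $B$ are set to zero. By Markov's inequality, $\mathbb P(\mathcal A)\ge3/4$.

The assumptions give $\theta n\asymp M/\rho_M$ and $n(\theta n)^d\asymp M^\alpha$. So the event in Lemma 5 has probability at least $c$. On that event, every geodesic visits $B$, and $L(x)-\mathbb EL(x)\ge W/2$. This proves both lower bounds.

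**Upper bound on wandering.** Put $\rho'=\rho_M/4$. We first show that, for $\Lambda>0$,
$$\mathbb P\big(\bar L(y)+\rho'|z(y)|>\Lambda\text{ for some site }y\ge0\text{ with }t(y)\le n\big)\le CM/\Lambda.\tag{8}$$

Let $p$ be $\pm\rho'$ times a coordinate vector of $\mathbb R^d$. Let $\mathcal B$ be the event that some site $y\ge0$ with $t(y)\le n$ satisfies $\bar L(y)+p\cdot z(y)>\Lambda$. On $\mathcal B$, let $Y$ be an earliest such site. Otherwise let $Y=x$.

Then $t(Y)$ is a bounded stopping time. Restarting this rule from $Y$ produces i.i.d. copies of $(Y,L(Y))$, whose paths concatenate. The law of large numbers, Fatou's lemma and continuity of $g$ give $\mathbb EL(Y)\le g(\mathbb EY)$. By Proposition 3(b),
$$\Lambda\mathbb P(\mathcal B)-2D-1\le\mathbb E[\bar L(Y)+p\cdot z(Y)]\le\bar g(\mathbb EY)+\rho'|z(\mathbb EY)|\le Cnh_M\le CM.$$
Summing over the $2d$ choices of $p$ proves (8).

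Now apply (8) to the environment reflected by $y\mapsto x-y$. On the lattice, also use Markov's inequality for the weight at $x$. Outside an event of probability $CM/\Lambda$, all sites $y\in[0,x]$ then satisfy
$$\bar L(0,y)+\rho'|z(y)|\le\Lambda,\qquad\bar L(y,x)\le2\Lambda,$$
and $\bar L(x)\ge-\Lambda$.

If $y$ lies on a geodesic, then $\bar L(0,y)+\bar L(y,x)=\bar L(x)$, and so $\rho'|z(y)|\le4\Lambda$. Take $\Lambda=K\rho'\theta n/4\asymp KM$. ∎

**Proof of Theorems A and C(1).** In the Poisson model, a volume-preserving diagonal map reduces the statement to the diagonal direction. In both theorems, the tangent form $\ell$ then satisfies
$$-C|z(u)|^2\le\bar g(u)\le-c|z(u)|^2$$
near $v$. By concavity, the upper bound extends to all of $\Sigma$ with a smaller $c$. Hence $S(\rho)\le C\rho^2$.

Take $\rho_1=1$ and $\gamma=(\alpha-q)/(q+1)$. Then $\beta=2\gamma$, which is less than $1$ exactly when $\alpha<(3q+1)/2$. Also $h_w=\rho_w^2$, so $(U_M)$ holds for every $M$.

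Choose a dyadic $M\asymp n^{1/(1+2\gamma)}=n^\chi$, and put $\theta=M^{-\gamma}$. Then $\theta n\asymp n^\xi$, and Proposition 6 applies for large $n$. Since $\ell(x_n)=ng(v)+O(1)$, it gives the stated scales. The density statement in C(1) is part of Theorem B, which we prove next. ∎

## 6. The lattice limit shape

In this section $\mathbb G=\mathbb Z^2$ and $2<\alpha<3$. We take $\gamma=0$. Thus $\beta=\alpha-2$, the parameter $\rho_w=\rho$ is constant, and $h_w=w^{-\beta}/\rho$. Condition $(U_M)$ now follows from the single inequality $S_M(\rho)\le Ah_M$.

We view linear forms as affine functions on $[0,1]$. Define the convex functions
$$F(p)=\max_{0\le u\le1}(g(u)+pu),\qquad F_M(p)=\max_{0\le u\le1}(g_M(u)+pu).$$
Their slopes at $p$ are the maximizing values of $u$, and so lie in $[0,1]$.

The next lemma bounds the effect of the weights above $M$ from both sides.

**Lemma 7.** *There is a constant $C$ such that the following hold for every dyadic $M$.*

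(i) *For $p\in\mathbb R$ and $0<\rho\le1$,*
$$F(p)\le\tfrac12\big(F_M(p-\rho)+F_M(p+\rho)\big)+CM^{-\beta}/\rho.$$

(ii) *Let $\varepsilon>0$ and let $\ell\ge g$ be affine. If $\max(g_M-\ell)\ge-\varepsilon$, then the interval $I=\{g_M\ge\ell-2\varepsilon\}$ satisfies*
$$|I|\le\max(\varepsilon,\,C\varepsilon^2M^\beta).$$

*Proof.* (i) Use the frame
$$v=\frac{F_M(p+\rho)-F_M(p-\rho)}{2\rho},\qquad\ell(u)=\tfrac12\big(F_M(p-\rho)+F_M(p+\rho)\big)-pu.$$
Then $g_M(u)-\ell(u)\pm\rho(u-v)\le0$, so $S_M(\rho)\le0$. Proposition 3(b) gives $g\le\ell+CM^{-\beta}/\rho$, which is (i).

(ii) Suppose $|I|>\varepsilon$. Let $v$ be the midpoint of $I$, and set
$$\rho=\frac{\varepsilon}{|I|},\qquad\theta=\frac{|I|}8,\qquad h=\rho\theta=\frac\varepsilon8,\qquad R=\frac{h_M}h=\frac{8M^{-\beta}|I|}{\varepsilon^2}.$$
We must show that $R$ is bounded, so assume $R\ge16$.

By concavity, $\bar g_M(u)\le-\rho\operatorname{dist}(u,I)$. Hence $S_M(\rho)\le4h$. Also $\bar g_M\ge-16h$ on the window. Proposition 4 therefore applies with $A=16$.

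Take $T=RM$ and $n=\lceil RM/h\rceil$. Then $\theta n\ge RM/\rho\ge16$, and the hypothesis of Lemma 5 holds with
$$D=CRM\log R.$$
Since $\theta=Rh^2M^{\alpha-2}$, we have $n^2\theta\ge R^3M^\alpha$. Put $W=R^{3/\alpha}M$, so that $n^2\theta W^{-\alpha}\ge1$.

Because $\alpha<3$, we have $W\ge16(D+M)$ once $R$ is large. Lemma 5, with $\mathcal A$ the sure event, then gives
$$0\ge\mathbb E\bar L(x)\ge cW-\mathbb E|\bar L_M(x)|\ge M\big(cR^{3/\alpha}-CR\log R\big).$$
This is impossible for large $R$. ∎

Put $\omega(p,\rho)=F(p+\rho)+F(p-\rho)-2F(p)$.

**Lemma 8.** *There are $c_1,C>0$ such that, for all $p\in\mathbb R$ and $0<\rho\le1$,*
$$\omega(p,(1+c_1)\rho)\le C\,\omega(p,\rho).$$

*Proof.* Write $\omega=\omega(p,\rho)$, and note that $\omega\le\rho$. Let $M$ be any dyadic number with $m:=M^{-\beta}\ge\rho\omega$; the value $M=1$ qualifies.

Let $P=[p-\rho,p+\rho]$. Subtract the chord of $F$ over $P$ from both $F$ and $F_M$, and call the results $\tilde F$ and $\tilde F_M$. By convexity, $-\omega\le\tilde F\le0$ on $P$. Also $\tilde F_M\le\tilde F$.

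For $p'\in P$, apply Lemma 7(i) to the interval between $p'$ and the farther endpoint of $P$. This gives $-\omega\le\frac12\tilde F_M(p')+Cm/\rho$. Thus
$$-\varepsilon\le\tilde F_M\le\tilde F\le0\quad\text{on }P,\qquad\text{where }\varepsilon=C_1m/\rho.\tag{9}$$

Let $p_0$ be an endpoint of $P$, and put $\ell(u)=F(p_0)-p_0u$. By (9), $\max(g_M-\ell)\ge-\varepsilon$. Lemma 7(ii) shows that $I=\{g_M\ge\ell-2\varepsilon\}$ has length at most $\varepsilon/\eta$, where $\eta=2c_1\rho$ and $c_1\le1/2$ is a small constant.

By concavity, $g_M-\ell$ decreases away from $I$ at rate at least $\eta$. So if $|p'-p_0|<\eta$, every maximizer of $g_M(u)+p'u$ lies in $I$. The slopes of $\tilde F_M$ on $(p_0-\eta,p_0+\eta)$ therefore differ by at most $\varepsilon/\eta$.

One half of this interval lies in $P$. By (9), the average slope on that half has absolute value at most $\varepsilon/\eta$. It follows that $\tilde F_M\le2\varepsilon$ on the other half.

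Apply Lemma 7(i) to this outer half, for each of the two endpoints $p_0$. We obtain
$$\tilde F\big(p\pm(1+c_1)\rho\big)\le Cm/\rho,$$
and hence $\omega(p,(1+c_1)\rho)\le Cm/\rho$. The infimum of the permitted values of $m$ is at most $2\rho\omega$, which completes the proof. ∎

**Proof of Theorem B.** Let $\mu=F''$. Since $g$ is bounded, the slopes of $F$ tend to $0$ at $-\infty$ and to $1$ at $+\infty$. So $\mu$ has total mass one. We have
$$\omega(p,\rho)=\int(\rho-|s-p|)^+\,\mu(ds).$$
Iterating Lemma 8 gives $\omega(p,4\rho)\le C\omega(p,\rho)$ for $\rho\le1/4$. Consequently,
$$\mu[p-3\rho,p+3\rho]\le C\,\mu(p-\rho,p+\rho).\tag{10}$$

If some open interval were $\mu$-null, (10) would force $\mu=0$. There are no atoms either, because $\mu\{p\}\le C\mu(p+\rho,p+3\rho)\to0$ as $\rho\to0$. Hence $F'$ is an increasing homeomorphism from $\mathbb R$ onto $(0,1)$. By Legendre duality its inverse is $-g'$. So $g$ is $C^1$ and strictly concave.

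Within a fixed bounded set, (10) shows that each half of an interval carries a fraction of its mass bounded away from $0$ and $1$. Repeated bisection gives (1) for $\mu$. The map $F'$ sends an interval $P$ to an interval of length $\mu(P)$ and $\nu$-mass $|P|$. Inverting the two inequalities therefore gives (1) for $\nu$.

Now fix a direction $v$, and let $\ell$ be the tangent there. Integrating $\nu$ and using (1), we get for small $\theta$
$$-\bar g(v\pm\theta)\asymp\theta\,\nu[v-\theta,v+\theta]\asymp\Omega_v(\theta)\asymp\Omega_v(3\theta).\tag{11}$$

It remains to find a curved direction in a given compact interval $I_0\subset(0,1)$. Every closed interval contains a closed subinterval with half its length and half its $\nu$-mass. Indeed, slide an interval from the left half to the right half and apply the intermediate value theorem.

Repeating this gives nested intervals $I_k$ with $|I_k|=2^{-k}|I_0|$ and $\nu(I_k)=2^{-k}\nu(I_0)$. At their common point $v$, (1) gives $\nu[v-\theta,v+\theta]\asymp\theta$. By (11), $v$ is curved. ∎

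**Proof of Theorem C(2).** With $\theta=b_n/n$, the defining equation becomes
$$\Omega_v(\theta)\,\theta^{-1/\alpha}=n^{2/\alpha-1}.\tag{12}$$
The ratio $\Omega_v(\theta)/\theta$ is positive and nondecreasing. So the left side of (12) is continuous and strictly increasing, and it tends to $0$ with $\theta$. Thus (12) has a unique solution for large $n$, and this solution tends to $0$.

Write $\Omega=\Omega_v(\theta)$. Then $a_n=n\Omega$ and $a_n^{-\beta}=\Omega^2/\theta\to0$, so $a_n\to\infty$.

Use the tangent frame at $v$. By (11) and concavity, there is $c_2>0$ such that, with $\rho=c_2\Omega/\theta$,
$$\bar g(u)\le-\rho|u-v|\qquad\text{whenever }|u-v|\ge\theta.$$
Hence $S(\rho)\le\rho\theta$. Since $g$ is differentiable, $\rho\to0$. By (11), $\bar g\ge-C\Omega$ on the window.

Choose a dyadic $M\asymp a_n$. Then
$$h_M=M^{-\beta}/\rho\asymp\Omega\asymp\rho\theta\asymp M/n,\qquad\theta n\asymp M/\rho\to\infty.$$
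All hypotheses of Proposition 6 hold, with $A$ independent of $n$. So $v$ has scales $(a_n,b_n)$.

By (1) and (11), $\Omega_v(\theta)\ge c\theta^{1+1/\delta}$. Then (12) gives $b_n\le Cn^{1-\delta'}$.

Finally, by differentiation of measures, $\nu[v-\theta,v+\theta]/\theta$ stays bounded above as $\theta\to0$ for Lebesgue-almost every $v$. It stays bounded away from zero for $\nu$-almost every $v$. By (11) and (12), these bounds give $b_n\ge cn^\xi$ and $b_n\le Cn^\xi$, respectively. ∎
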